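\documentclass[11pt,reqno]{amsproc}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Inviscid SQG from many-body quantum dynamics]
{Weak Solutions and Sharp Fronts of Inviscid SQG\\
from Many-Body Quantum Dynamics}
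\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the inviscid surface quasi-geostrophic equation from the
Schr\"odinger evolution of $N$ electrons in the lowest Landau level,
interacting through the unregularized Coulomb potential.  The derivation is
global in time and assumes no regularity.  Along subsequences, the empirical
measure converges in law to a possibly random weak solution that takes values
in $[0,1]$ and conserves the Hamiltonian.  The limit is deterministic as long
as a solution with Lipschitz velocity exists.  For a completely filled droplet
it is given by SQG contour dynamics as long as the contour stays smooth,
although the velocity is then unbounded.  In that case the $L^1$ error is
$O(N^{-1/2}\log N)$, which is optimal up to the logarithm.  Both compactness
and stability come from the exclusion principle.
\end{abstract}

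\maketitle

\section{Introduction and main results}\label{sec:intro}

The inviscid surface quasi-geostrophic (SQG) equation
\begin{equation}\label{eq:sqg}
 \partial_t\theta+u\cdot\nabla\theta=0,\qquad
 u=\nabla^\perp\Lambda^{-1}\theta,\qquad \Lambda=(-\Delta)^{1/2},
\end{equation}
was proposed in \cite{CMT} as a planar model for the growth of gradients in
three-dimensional ideal flow.  A smooth solution on $\R^2$ keeps the range of
its initial datum, and it keeps the Hamiltonian
\[
 \mathcal H(\theta)=\frac12\|\Lambda^{-1/2}\theta\|_{L^2}^2
 =\frac1{4\pi}\iint\frac{\theta(x)\theta(y)}{|x-y|}\dd x\dd y,
\]
which is the Coulomb energy of a charge confined to a plane.

The global theory of \eqref{eq:sqg} is a theory of weak solutions.  Their
existence goes back to Resnick \cite{Resnick} and Marchand \cite{Marchand}.
Solutions that conserve $\mathcal H$ were obtained for critical Lebesgue data
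in \cite{DLP,DY}, and for data in the Lorentz space $L^{4/3,2}$ by Constantin,
Ignatova and Nguyen \cite{CIN}.  Each of these constructions modifies the
equation and then removes the modification by compactness.  The weak
formulation also admits solutions in $C_tL^p$, $p<3$, that do not conserve
$\mathcal H$ \cite{Dai}.  The best understood discontinuous solutions are the
sharp fronts $\theta=\one_{D_t}$, for which there is a local theory
\cite{Rodrigo,Gancedo,CCG,ChenSun}.

It is natural to ask whether weak solutions and sharp fronts describe an
actual system of particles.  For the two-dimensional Euler equation, Schochet
\cite{Schochet} obtained weak solutions as limits of point vortices, for all
times.  His argument uses the boundedness of the symmetrized kernel.  For SQG
that kernel has size $|x-y|^{-1}$, and a single tight pair of particles can
contribute to the nonlinearity at leading order.  The mean-field theorem of
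Serfaty and Duerinckx \cite{Serfaty} does cover SQG point vortices, but it
requires a limit with Lipschitz velocity.  It does not apply after a loss of
regularity, and it does not apply to a sharp front.

In this paper we answer the question for the standard Hamiltonian of the
quantum Hall effect, which describes electrons in the lowest Landau level with
Coulomb repulsion.  We show that its large scale dynamics is governed by weak
solutions of \eqref{eq:sqg} for all times, and that the edge of a filled
droplet moves as an SQG sharp front.  The second statement justifies the
contour dynamics proposed on physical grounds by Wexler and Dorsey \cite{WD}.

The corresponding problem for ground states was solved by Lieb, Solovej and
Yngvason \cite{LSY}.  Two results on the dynamics are close to ours.  P\'erice
and Rougerie \cite{PR} derive a drift equation from the magnetic Hartree
equation with smooth potentials.  Ben-Porat \cite{BP} derives regular solutions
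of the Euler equation from magnetic many-body dynamics with logarithmic
interaction, by the modulated energy method.  We are not aware of an earlier
derivation of weak solutions or sharp fronts of SQG from the many-body
Schr\"odinger equation.

\subsection{The equation and functional setting}

We write $x=(x^1,x^2)$ and $x^\perp=(-x^2,x^1)$.  The kernel of $\Lambda^{-1}$
is $G(x)=(2\pi|x|)^{-1}$.  For a test function $\varphi$ set
\begin{equation}\label{eq:A}
 A_\varphi(x,y)=\nabla^\perp G(x-y)\cdot
 \bigl(\nabla\varphi(x)-\nabla\varphi(y)\bigr),
 \qquad\text{so that}\qquad
 |A_\varphi(x,y)|\le\frac{\|\nabla^2\varphi\|_{L^\infty}}{|x-y|},
\end{equation}
and let
\[
 \cN(\theta,\varphi)=\frac12\iint A_\varphi(x,y)\theta(x)\theta(y)\dd x\dd y .
\]
Let $\cP$ be the set of nonnegative measures on $\R^2$ of mass at most one.
It is compact and metrizable in the vague topology.  Let $\cK\subset\cP$ be the
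closed subset of measures with a density $0\le\theta\le1$.  For $\theta\in\cK$
the velocity $u$ belongs to $L^2$, and
$\cN(\theta,\varphi)=\int\theta u\cdot\nabla\varphi$.  The following is the
definition in \cite{CIN}, restricted to $\cK$.

\begin{definition}[Weak solution]
A curve $\theta\in C([0,\infty);\cK)$ is a weak solution of \eqref{eq:sqg} with
datum $\theta_0$ if, for all $t\ge0$ and $\varphi\in C_c^\infty(\R^2)$,
\begin{equation}\label{eq:weak}
 \int\theta(t)\varphi=\int\theta_0\varphi+\int_0^t\cN(\theta(s),\varphi)\dd s .
\end{equation}
Solutions on $[0,T]$ are defined in the same way.
\end{definition}

We turn to the particles.  Let $N\ge2$, and fix the magnetic length $\ell$ by
\begin{equation}\label{eq:scaling}
 2\pi\ell^2N=1 .
\end{equation}
The lowest Landau level $\cL\subset L^2(\R^2)$ is the ground state space of
$|\mathsf p|^2$, where $\mathsf p=-i\nabla-x^\perp/(2\ell^2)$.  It consists of
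the square integrable functions $f(x^1+ix^2)e^{-|x|^2/(4\ell^2)}$ with $f$
entire.  The orthogonal projection onto $\cL$ has the kernel
\[
 \Pi(x,y)=N\exp\Bigl(-\frac{|x-y|^2}{4\ell^2}
 -\frac{i\,x^\perp\cdot y}{2\ell^2}\Bigr).
\]
Let $\cF_n$ be the antisymmetric part of $\cL^{\otimes n}$.  We study
\begin{equation}\label{eq:schrodinger}
 i\partial_t\Psi_N=H_N\Psi_N,\qquad
 H_N=\Pi^{\otimes N}\sum_{1\le i<j\le N}\frac1{|x_i-x_j|}\,\Pi^{\otimes N},
 \qquad \Psi_N(t)\in\cF_N,\quad\|\Psi_N(t)\|=1 .
\end{equation}
Since $|f(x)|^2\le N\|f\|_{L^2}^2$ on $\cL$, each pair term defines a bounded
quadratic form on $\cL^{\otimes N}$.  Hence $H_N$ is bounded and self-adjoint.

No small coupling constant has been inserted.  Condition \eqref{eq:scaling}
chooses the unit of length so that $N$ electrons can fill a region of area
one, and the coefficient of the Coulomb potential chooses the unit of time.

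The positions $(x_1,\dots,x_N)$ at time $t$ have the law $|\Psi_N(t)|^2$.
This makes $\mu_N(t)=N^{-1}\sum_j\delta_{x_j}$ a random element of $\cP$.  The
$m$-particle densities are
\[
 \theta_N^{(m)}(t,x_1,\dots,x_m)
 =\frac{N!}{N^m(N-m)!}\int|\Psi_N(t)|^2\dd x_{m+1}\cdots dx_N,
 \qquad\theta_N=\theta_N^{(1)} .
\]

\subsection{Main theorems}

\begin{theorem}[Global derivation of weak solutions]\label{thm:global}
Let $\theta_0\in\cK$ have mass one.  There are initial states for which
$\mu_N(0)\to\theta_0$ in probability.  For every such sequence of states the
following statements hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Every subsequence has a further subsequence, and a probability measure
$\mathbb P$ on $C([0,\infty);\cK)$, such that for every $t\ge0$ the law of
$\mu_N(t)$ converges to the law of $\theta(t)$ under $\mathbb P$.
\item $\mathbb P$-almost every $\theta$ is a global weak solution of
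\eqref{eq:sqg} with datum $\theta_0$, and
\[
 \int\theta(t)=1,\qquad\mathcal H(\theta(t))=\mathcal H(\theta_0)
 \qquad\text{for every }t\ge0 .
\]
\item If there is a weak solution $\bar\theta$ on $[0,T]$ with datum $\theta_0$
whose velocity satisfies $\nabla\bar u\in L^1(0,T;L^\infty)$, then the whole
sequence $\mu_N(t)$ converges in probability to $\bar\theta(t)$ for
$0\le t\le T$.
\end{enumerate}
\end{theorem}

Let $\Sigma$ be a finite disjoint union of circles.  A \emph{regular front} on
$[0,T]$ is a family of bounded open sets $D_t$ of area one whose boundaries are
parametrized by embeddings $z(t,\cdot):\Sigma\to\R^2$, with
$z\in C^1([0,T];C^8(\Sigma))$.  We require that $n=z_s^\perp/|z_s|$ point into
$D_t$, and that $z$ solve the SQG contour equation
\begin{equation}\label{eq:contour}
 \partial_tz(t,s)\cdot n(t,s)
 =-\int_\Sigma G\bigl(z(t,s)-z(t,s')\bigr)\,n(t,s)\cdot z_s(t,s')\dd s' .
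\end{equation}
A smooth Jordan curve enclosing unit area generates a regular front for some
positive time \cite{Gancedo}.  The rotating patches of \cite{CCGS} are
examples for every $T$.

\begin{theorem}[Derivation of contour dynamics]\label{thm:front}
Let $D_t$ be a regular front on $[0,T]$.  For a solution of
\eqref{eq:schrodinger} set
\[
 \cM_N(t)=\int|\theta_N(t)-\one_{D_t}|\,\min\{\dist(x,\partial D_t),1\}\dd x .
\]
There is a constant $C$, depending only on the front, such that
\begin{equation}\label{eq:stability}
 \|\theta_N(t)-\one_{D_t}\|_{L^1}^2+\cM_N(t)
 \le C\Bigl(\cM_N(0)+\frac{\log^2N}{N}\Bigr),\qquad0\le t\le T .
\end{equation}
There are Slater determinants $\Psi_N(0)$ with $\cM_N(0)\le C/N$.  For any
states that satisfy this bound, and every fixed $m\ge1$,
\begin{equation}\label{eq:rate}
 \sup_{0\le t\le T}
 \bigl\|\theta_N^{(m)}(t)-\one_{D_t}^{\otimes m}\bigr\|_{L^1}
 \le C_m\frac{\log N}{\sqrt N}.
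\end{equation}
Every state in $\cF_N$ satisfies
$\|\theta_N-\one_{D_t}\|_{L^1}\ge C^{-1}N^{-1/2}$.
\end{theorem}

Thus, in the mean, the edge of the droplet stays within $O(\log N)$ magnetic
lengths of the SQG front over macroscopic times.  Both theorems also hold for
the unprojected magnetic Schr\"odinger equation, with initial states in
$\cF_N$, if the cyclotron frequency is at least $N^6$.  This is shown in
Appendix~\ref{app:full}.

Three limitations should be stated.  Outside Theorem~\ref{thm:global}(iii) and
Theorem~\ref{thm:front}, we do not know whether the limit is unique or
deterministic.  The data lie in $\cK$ rather than in all of $L^{4/3,2}$,
because no other limits are possible in this model.  Finally, the frequency
$N^6$ is much larger than the value $N^{1/2}$ above which the projection onto
$\cL$ is expected to be accurate.

\subsection{Main ideas and organization}

In \cite{CIN}, the part of the symmetrized nonlinearity near the diagonal is
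controlled by a bound on the large values of $\theta$.  Here that role is
played by the exclusion principle.  It gives $\theta_N^{(m)}\le1$ for every
state, however correlated, so we never need to show that $\Psi_N(t)$ stays
close to a Slater determinant.  The main step is to prove that the commutator
of $H_N$ with the density agrees with the symmetrized SQG nonlinearity, up to
an error $O(\ell\log N)$ in operator norm.  For this we use the algebra of
magnetic translations, as in \cite{GMP}.  The passage from the resulting
hierarchy to a measure on solutions follows the approach of Spohn \cite{Spohn}
to the Vlasov equation.

For a droplet, the exclusion principle also fixes the sign of
$\theta_N-\one_{D_t}$ on each side of the front.  The quantity $\cM_N$ is
therefore comparable to the expectation of a single observable, built from the
signed distance to $\partial D_t$.  Distance-weighted functionals of this kind
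appear in the stability of circular vortex patches \cite{SV} and in
weak--strong uniqueness for curves and interfaces \cite{JS,FH}.  Counting
excitations in order to control a many-body state is the idea of \cite{PP}.
To reach the scale $\ell$ we show that all error terms are localized at the
edge or on excitations.  Inside the droplet this requires rewriting them in
terms of holes.

Section~\ref{sec:pauli} collects the consequences of the exclusion principle,
and Section~\ref{sec:commutator} contains the commutator estimate.
Theorem~\ref{thm:global} is proved in Section~\ref{sec:compactness}, except for
the existence of initial states.  That construction and the proof of
Theorem~\ref{thm:front} are in Section~\ref{sec:front}.

\section{Exclusion principle estimates}\label{sec:pauli}

Inner products are antilinear in the first argument.  The coherent states
$e_x=N^{-1/2}\Pi(\cdot,x)$ are unit vectors of $\cL$.  With
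$c(h)=e^{-|h|^2/(4\ell^2)}$, they satisfy
\begin{equation}\label{eq:coherent}
 \ip{e_x}{f}=N^{-1/2}f(x)\quad(f\in\cL),\qquad
 |e_x(y)|=N^{1/2}c(x-y),\qquad|\ip{e_x}{e_y}|=c(x-y).
\end{equation}
On $\bigoplus_n\cF_n$, with $\ell$ fixed, we use the annihilation operators
\[
 (a(f)\Psi)(x_2,\dots,x_n)
 =\sqrt n\int\overline{f(x)}\,\Psi(x,x_2,\dots,x_n)\dd x,\qquad f\in\cL,
\]
and their adjoints $a^*(f)$.  They obey the anticommutation relations
\begin{equation}\label{eq:car}
 a(f)a(g)+a(g)a(f)=0,\qquad a(f)a^*(g)+a^*(g)a(f)=\ip fg .
\end{equation}
We abbreviate $a_x=a(e_x)$, so that $a_x\Psi=(n/N)^{1/2}\Psi(x,\cdot)$ on
$\cF_n$.  For $F\in L^1+L^\infty$ put
\[
 X_F=\int F(y)\,a_y^*a_y\dd y .
\]
On $\cF_n$ this operator equals $N^{-1}\sum_j(\Pi F\Pi)^{(j)}$, where the
superscript indicates the variable on which an operator acts.

In this section and the next, $\Psi\in\cF_N$ is an arbitrary unit vector, and
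$\theta$, $\theta^{(m)}$ are its densities.  By \eqref{eq:car},
\begin{equation}\label{eq:densities}
 \theta^{(m)}(x_1,\dots,x_m)=\|a_{x_m}\cdots a_{x_1}\Psi\|^2,\qquad
 1-\theta(x)=\|a_x^*\Psi\|^2,\qquad
 \ip\Psi{X_F\Psi}=\int F\theta .
\end{equation}

\begin{lemma}\label{lem:pauli}
The following bounds hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $0\le\theta^{(m+1)}(x_1,\dots,x_m,y)\le\theta^{(m)}(x_1,\dots,x_m)\le1$.
\item For any kernels $J_1$ and $J_2$,
\[
 \iint|J_1+J_2|\,\theta^{(2)}\le
 \sup_y\int|J_1(x,y)|\dd x+\|J_2\|_{L^\infty}.
\]
The same is true with $\theta^{(2)}$ replaced by $\vartheta\otimes\vartheta$,
$\vartheta\in\cK$.  In particular,
$\iint|A_\varphi|\theta^{(2)}\le C\|\nabla^2\varphi\|_{L^\infty}$.
\item For real $F_1,F_2$ and $n\le N+1$, the norm of $X_{F_1+F_2}$ on $\cF_n$
is at most $\|F_1\|_{L^1}+2\|F_2\|_{L^\infty}$.
\item If $F\in L^1$ and $f=\Pi F$, then
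\[
 \|a(f)\Psi\|\le\sqrt N\int|F|\sqrt\theta,\qquad
 \|a^*(f)\Psi\|\le\sqrt N\int|F|\sqrt{1-\theta}.
\]
\item $|\theta(x)-\theta(y)|\le2|x-y|/\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The relations \eqref{eq:car} give $\|a(f)\|\le\|f\|$, which proves (i).  For
(ii), use $\theta^{(2)}(x,y)\le\theta(y)$ on the first kernel and
$\iint\theta^{(2)}\le1$ on the second.  The last assertion of (ii) follows by
splitting \eqref{eq:A} at $|x-y|=1$.  If $\Xi\in\cF_n$ is a unit vector, the
function $\|a_y\Xi\|^2$ is bounded by one and has integral $n/N$.  This gives
(iii).  Assertion (iv) follows from $\Pi F=\sqrt N\int F(y)e_y\dd y$ and
\eqref{eq:densities}.  Finally, there is a unimodular number $\lambda$ with
$\|e_x-\lambda e_y\|^2=2-2c(x-y)\le|x-y|^2/\ell^2$.  Hence $\sqrt\theta$ is
$\ell^{-1}$-Lipschitz, and (v) follows.
\end{proof}

The next identity exchanges particles and holes.  Let $\mathsf u$ be a bounded
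self-adjoint operator on $\cL$, and let $U=\sum_j\mathsf u^{(j)}$ on each
$\cF_n$.  Then
\begin{equation}\label{eq:holes}
 a^*(f)Ua(g)=\ip gfU-\ip g{\mathsf uf}
 -a(g)Ua^*(f)+a(g)a^*(\mathsf uf)+a(\mathsf ug)a^*(f).
\end{equation}
Indeed, $[U,a^*(f)]=a^*(\mathsf uf)$ and $[U,a(g)]=-a(\mathsf ug)$ give
\[
 a^*(f)Ua(g)+a(g)Ua^*(f)=\ip gfU+a(g)a^*(\mathsf uf)-a^*(f)a(\mathsf ug),
\]
and we apply \eqref{eq:car} to the last term.

\begin{lemma}[Pair correlations near a droplet]\label{lem:pair}
Let $D\subset\R^2$ be measurable, $\bar\theta=\one_D$, $w=\theta-\bar\theta$,
and
\[
 w^{(2)}=\theta^{(2)}-\theta\otimes\bar\theta-\bar\theta\otimes\theta
 +\bar\theta\otimes\bar\theta .
\]
Then, with $c=c(x-y)$,
\begin{equation}\label{eq:pair}
\begin{split}
 \bigl|w^{(2)}(x,y)+\bar\theta(x)\bar\theta(y)c^2\bigr|
 \le{}&\min\{|w(x)|,|w(y)|\}\\
 &+3c\,\bigl(|w(x)|+|w(y)|+|\bar\theta(x)-\bar\theta(y)|\bigr).
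\end{split}
\end{equation}
If $|D|=1$, then also
\begin{equation}\label{eq:chaos}
 \|\theta^{(m)}-\bar\theta^{\otimes m}\|_{L^1}\le m\|w\|_{L^1}+m^2/N .
\end{equation}
\end{lemma}

\begin{proof}
If $x,y\notin D$, then $w^{(2)}=\theta^{(2)}$ and Lemma~\ref{lem:pauli}(i)
applies.

If $x\in D$ and $y\notin D$, then
$-w^{(2)}=\theta(y)-\theta^{(2)}(x,y)=\|a_x^*a_y\Psi\|^2$.  This is at most
$\theta(y)=|w(y)|$.  Since $a_x^*a_y=\ip{e_y}{e_x}-a_ya_x^*$, it is also at
most $(c+|w(x)|^{1/2})^2\le|w(x)|+3c$.  The opposite case is symmetric.

If $x,y\in D$, we apply \eqref{eq:holes} with $U=a_y^*a_y$ and $f=g=e_x$, and
we use $\|a_ya_x^*\Psi\|^2=\|a_x^*\Psi\|^2-\|a_y^*a_x^*\Psi\|^2$.  The result is
\[
 w^{(2)}(x,y)+c^2=\|a_y^*a_x^*\Psi\|^2
 +2\operatorname{Re}\bigl(\ip{e_y}{e_x}\ip{a_x^*\Psi}{a_y^*\Psi}\bigr).
\]
The first term is at most $\min\{|w(x)|,|w(y)|\}$, and the modulus of the
second is at most $c(|w(x)|+|w(y)|)$.  This proves \eqref{eq:pair}.

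When $|D|=1$, the bound $\theta^{(m)}\le1$ shows that the left side of
\eqref{eq:chaos} equals
$1-\int\theta^{(m)}+2\int_{(D^m)^c}\theta^{(m)}$.  Here
$\int\theta^{(m)}\ge1-m^2/N$, and
$\int_{(D^m)^c}\theta^{(m)}\le m\int_{D^c}\theta=\frac m2\|w\|_{L^1}$.
\end{proof}

\begin{lemma}[Filled states]\label{lem:slater}
Let $|D|=1$ and $0\le\phi\in C_c^2(\R^2)$.  There is a Slater determinant in
$\cF_N$ whose density satisfies
\[
 \int\phi\,\theta\ge\int_D\phi-C\ell^2\|\nabla^2\phi\|_{L^\infty}.
\]
\end{lemma}

\begin{proof}
The operator $T=\Pi\phi\Pi$ is nonnegative and of trace class.  Take the Slater
determinant of orthonormal eigenfunctions for its $N$ largest eigenvalues
$\lambda_j$.  The operator $\gamma=\Pi\one_D\Pi$ satisfies $0\le\gamma\le1$ and
$\tr\gamma=N$, so $\tr(T\gamma)\le\sum_{j\le N}\lambda_j$.  Consequently
\[
 \int\phi\,\theta=\frac1N\sum_{j\le N}\lambda_j\ge\frac1N\tr(T\gamma)
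 =\int_D\phi*(Nc^2).
\]
The kernel $Nc^2$ is a centered Gaussian of mass one and second moment
$2\ell^2$.  Taylor's formula finishes the proof.
\end{proof}

\section{The symmetrized commutator}\label{sec:commutator}

Along \eqref{eq:schrodinger}, the time derivative of $\int\varphi\theta_N$ is
the expectation of $i[H_N,X_\varphi]$.  We now compare this operator with the
SQG nonlinearity.  For $\varphi(x)=\int e^{ik\cdot x}\hat\varphi(k)\dd k$ set
\[
 \|\varphi\|_*=\int(1+|k|)^4|\hat\varphi(k)|\dd k\le C\|\varphi\|_{H^6}.
\]

\begin{proposition}\label{prop:commutator}
Let $D$ be either empty or a bounded open set with $C^1$ boundary.  For every
unit vector $\Psi\in\cF_N$,
\begin{equation}\label{eq:commutator}
 \Bigl|\ip\Psi{i[H_N,X_\varphi]\Psi}-\frac12\iint A_\varphi\,\theta^{(2)}\Bigr|
 \le C_D\|\varphi\|_*\,\ell\log N\,\bigl(\|\theta-\one_D\|_{L^1}+\ell\bigr).
\end{equation}
Here $C_D=C(1+|D|+|\partial D|)$, with $C$ an absolute constant and
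$|\partial D|$ the length of the boundary.
\end{proposition}

For $D=\emptyset$ the right side is $O(\ell\log N)$, uniformly in the state.
For a state close to a filled droplet it gains almost another power of $\ell$.
By linearity it suffices to consider $\varphi(x)=e^{ik\cdot x}$, $k\ne0$, and
to prove \eqref{eq:commutator} with $(1+|k|)^4$ in place of $\|\varphi\|_*$.
We fix $k$ for the rest of the section.

\subsection{An exact formula}

The magnetic translations
\[
 (\tau_qf)(y)=e^{iq\cdot y/2}f(y+\ell^2q^\perp),\qquad q\in\R^2,
\]
are unitary, with $\tau_q^*=\tau_{-q}$ and $\tau_{q/2}^2=\tau_q$.  Direct
substitution gives
\begin{equation}\label{eq:translate}
 (\tau_qe_x)(y)=e^{iq\cdot x}\,e_x(y)
 \exp\Bigl(\tfrac12(iq-q^\perp)\cdot(y-x)-\tfrac14\ell^2|q|^2\Bigr).
\end{equation}
The function $(iq-q^\perp)\cdot y$ is holomorphic in $y^1+iy^2$, and the
coherent states span a dense subspace of $\cL$.  Thus $\tau_q$ maps $\cL$ onto
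itself and commutes with $\Pi$.  Moreover,
\begin{equation}\label{eq:gmp}
 \Pi e^{ik\cdot x}\Pi=e^{-\ell^2|k|^2/4}\tau_k\qquad\text{on }\cL .
\end{equation}
Indeed, both sides have the expectation $e^{ik\cdot x-\ell^2|k|^2/2}$ in the
state $e_x$, and by holomorphy these expectations determine a bounded operator
on $\cL$.

Put $\delta=\ell^2k^\perp/2$, and define
\[
 E(h)=\frac{G(h-\delta)-G(h+\delta)}{\ell^2},\qquad
 U_x=X_{E(x-\cdot)},\qquad
 \mathsf u_x=N^{-1}\Pi E(x-\cdot)\Pi .
\]
The function $E$ is real and odd.  It is also odd under reflection across the
line $\R k$, and
\[
 |E(h)|\le\frac{|k|}{|h-\delta|\,|h+\delta|}.
\]
With $M=(1+|k|)\log N$, it follows that
\begin{equation}\label{eq:E}
 \int_{|h|\le1+2|\delta|}|E|\le C|k|\log\Bigl(2+\frac1{|\delta|}\Bigr)\le CM,
 \qquad\sup_{|h|\ge1+2|\delta|}|E|\le|k| .
\end{equation}
By Lemma~\ref{lem:pauli}(iii), $\|U_x\|\le CM$ on $\cF_n$ for $n\le N+1$.

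Let $V(h)=|h|^{-1}$, and let $V_{12}$ be multiplication by $V(x_1-x_2)$.
Conjugation by $\tau_q^{(1)}$ replaces $V(h)$ by $V(h+\ell^2q^\perp)$.
Splitting $\tau_k$ into two equal factors, we obtain, in the sense of
quadratic forms,
\[
 \ip\Psi{[V_{12},\tau_k^{(1)}]\Psi}
 =\int\bigl(V(x_1-x_2-\delta)-V(x_1-x_2+\delta)\bigr)\,
 \overline{\tau^{(1)}_{-k/2}\Psi}\;\tau^{(1)}_{k/2}\Psi .
\]
By \eqref{eq:gmp} and the antisymmetry of $\Psi$, the expectation of
$i[H_N,X_\varphi]$ equals $i(N-1)e^{-\ell^2|k|^2/4}$ times this expression.
Next, $NV=G/\ell^2$ by \eqref{eq:scaling}.  Also, by \eqref{eq:translate},
\[
 (\tau^{(1)}_{\pm k/2}\Psi)(x,\cdot)=a(\tau_{\mp k/2}e_x)\Psi
 =e^{\pm ik\cdot x/2}\,a(g_\pm)\Psi,
\]
where $g_\pm\in\cL$ depends on $x$ and is given by
\begin{equation}\label{eq:g}
 g_\pm(y)=e_x(y)\exp\Bigl(\pm\tfrac14(k^\perp-ik)\cdot(y-x)
 -\tfrac1{16}\ell^2|k|^2\Bigr).
\end{equation}
Writing $S_x(f,g)=\ip{a(f)\Psi}{U_xa(g)\Psi}$, we arrive at
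\begin{equation}\label{eq:exact}
 \ip\Psi{i[H_N,X_\varphi]\Psi}
 =ie^{-\ell^2|k|^2/4}\int e^{ik\cdot x}S_x(g_-,g_+)\dd x .
\end{equation}

Since $\int\|a(g_\pm)\Psi\|^2\dd x=1$, the right side is at most $CM$ in
modulus.  We also have $\iint|A_\varphi|\theta^{(2)}\le C|k|^2$.  If
$\ell|k|>1$, both bounds are at most $C\ell^2(1+|k|)^4\log N$, and
\eqref{eq:commutator} follows.  From now on we assume that $\ell|k|\le1$.

\subsection{Localization of the error}

Let $w=\theta-\one_D$.  We claim that
\begin{equation}\label{eq:claim}
 \int\bigl|S_x(g_-,g_+)-S_x(e_x,e_x)\bigr|\dd x
 \le C\ell|k|M\bigl(\|w\|_{L^1}+\ell|\partial D|+\ell|k||D|\bigr).
\end{equation}
Set $\eta(h)=\ell^{-2}e^{-|h|^2/(8\ell^2)}$ and
$\tilde\eta=(M+\ell^2|E|)\eta$.  From \eqref{eq:coherent} and \eqref{eq:g},
\begin{equation}\label{eq:g-bounds}
 |g_\pm(y)|+|e_x(y)|\le CN^{-1/2}\eta(x-y),\qquad
 |g_\pm(y)-e_x(y)|\le C\ell|k|N^{-1/2}\eta(x-y).
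\end{equation}
For $x\notin D$ we expand
$S_x(g_-,g_+)-S_x(e_x,e_x)=S_x(g_--e_x,g_+)+S_x(e_x,g_+-e_x)$ and apply
Lemma~\ref{lem:pauli}(iv).  This gives
\begin{equation}\label{eq:outside}
 |S_x(g_-,g_+)-S_x(e_x,e_x)|\le C\ell|k|M\,\bigl(\eta*\sqrt\theta\bigr)^2(x).
\end{equation}

For $x\in D$ we pass to holes.  By \eqref{eq:holes},
\[
 S_x(f,g)=\ip gf\ip\Psi{U_x\Psi}-\ip g{\mathsf u_xf}-S_x'(f,g),
\]
where
\[
 S_x'(f,g)=\ip{a^*(g)\Psi}{U_xa^*(f)\Psi}
 -\ip{a^*(g)\Psi}{a^*(\mathsf u_xf)\Psi}
 -\ip{a^*(\mathsf u_xg)\Psi}{a^*(f)\Psi}.
\]
Formula \eqref{eq:g} yields
\[
 \overline{g_+(y)}\,g_-(y)
 =|e_x(y)|^2\exp\bigl(\tfrac i2k\cdot(y-x)-\tfrac18\ell^2|k|^2\bigr).
\]
Hence $\ip{g_+}{g_-}=e^{-\ell^2|k|^2/4}$.  As a function of $y-x$, this product
is even under reflection across $\R k$, and so is $|e_x|^2$.  Since $E$ is odd
under the same reflection,
\[
 \ip{g_+}{\mathsf u_xg_-}=\ip{e_x}{\mathsf u_xe_x}=0 .
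\]
It remains to estimate $S_x'$.  Let $p=\sqrt{1-\theta}$.  If $f\in\cL$ and
$|f|\le\lambda N^{-1/2}\eta(x-\cdot)$, then Lemma~\ref{lem:pauli}(iv) gives
\[
 \|a^*(f)\Psi\|\le\lambda(\eta*p)(x),\qquad
 M\|a^*(f)\Psi\|+\|a^*(\mathsf u_xf)\Psi\|\le C\lambda(\tilde\eta*p)(x).
\]
We expand the difference as before and use \eqref{eq:g-bounds}.  The result is
\begin{equation}\label{eq:inside}
 |S_x(g_-,g_+)-S_x(e_x,e_x)|
 \le C\ell^2|k|^2M+C\ell|k|\,(\eta*p)(x)\,(\tilde\eta*p)(x).
\end{equation}

Suppose that $\kappa\ge0$ satisfies $\int(1+|h|/\ell)\kappa(h)\dd h\le m_0$.
We have $\theta\le|w|+\one_D$, $p^2\le|w|+\one_{D^c}$, and
$|D\,\triangle\,(D+h)|\le|h|\,|\partial D|$.  The Cauchy--Schwarz inequality
therefore gives
\[
 \int_{D^c}\bigl(\kappa*\sqrt\theta\bigr)^2+\int_D(\kappa*p)^2
 \le Cm_0^2\bigl(\|w\|_{L^1}+\ell|\partial D|\bigr).
\]
This applies to $\eta$ with $m_0=C$, and by \eqref{eq:E} it applies to
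$\tilde\eta$ with $m_0=CM$.  Integrating \eqref{eq:outside} over $D^c$ and
\eqref{eq:inside} over $D$ proves \eqref{eq:claim}.

\subsection{Symmetrization}

We have $S_x(e_x,e_x)=\int E(x-y)\theta^{(2)}(x,y)\dd y$.  Because $E$ is odd
and $\theta^{(2)}$ is symmetric,
\[
 i\int e^{ik\cdot x}S_x(e_x,e_x)\dd x
 =\frac i2\iint E(x-y)\bigl(e^{ik\cdot x}-e^{ik\cdot y}\bigr)
 \theta^{(2)}(x,y)\dd x\dd y .
\]
If $E$ is replaced by $k\cdot\nabla^\perp G$, the right side becomes
$\frac12\iint A_\varphi\theta^{(2)}$.  Taylor's formula gives
$|E-k\cdot\nabla^\perp G|\le C|k||\delta|^2|h|^{-4}$ for $|h|\ge2|\delta|$.  On
$|h|\le2|\delta|$ we estimate the two functions separately.  By
Lemma~\ref{lem:pauli}(ii), the error caused by the replacement is at most
\[
 |k|\int|h|\,\bigl|E(h)-k\cdot\nabla^\perp G(h)\bigr|\dd h
 \le C|k|^2|\delta|\le C\ell^2|k|^3 .
\]
Finally, multiplying $\frac12\iint A_\varphi\theta^{(2)}$ by
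$e^{-\ell^2|k|^2/4}$ changes it by at most $C\ell^2|k|^4$.  Together with
\eqref{eq:exact} and \eqref{eq:claim}, these bounds prove
Proposition~\ref{prop:commutator}.\qed

\section{Compactness and the limit equation}\label{sec:compactness}

We prove assertions (i)--(iii) of Theorem~\ref{thm:global}.  Let $P_N(t)$ be
the law of $\mu_N(t)$ on $\cP$.  Test functions in this section are real and
belong to $C_c^\infty(\R^2)$.

\subsection{Compactness of the laws}

To a monomial $F(\mu)=\prod_{j=1}^n\int\varphi_j\dd\mu$ we associate the
operator $\widehat F=X_{\varphi_1}\cdots X_{\varphi_n}$ on $\cF_N$.  Expand
$F(\mu_N)$ and $\widehat F$ as sums over $n$-tuples of particles.  A tuple with
distinct entries has the same expectation in both sums, and there are only
$O(N^{n-1})$ other tuples.  Hence, uniformly in $t$,
\begin{equation}\label{eq:moments}
 \ip{\Psi_N(t)}{\widehat F\Psi_N(t)}
 =\int F\dd P_N(t)+O(N^{-1})
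 =\int\varphi_1\otimes\dots\otimes\varphi_n\,\theta_N^{(n)}(t)+O(N^{-1}).
\end{equation}
Proposition~\ref{prop:commutator} with $D=\emptyset$ and
Lemma~\ref{lem:pauli}(ii) bound the self-adjoint operator $i[H_N,X_\varphi]$
uniformly in $N$.  By the Leibniz rule,
\begin{equation}\label{eq:leibniz}
 \frac d{dt}\ip{\Psi_N}{\widehat F\Psi_N}
 =\sum_{j=1}^n
 \ip{\Psi_N}{X_{\varphi_1}\cdots i[H_N,X_{\varphi_j}]\cdots X_{\varphi_n}\Psi_N},
\end{equation}
so the left side of \eqref{eq:moments} is Lipschitz in $t$, uniformly in $N$.
The monomials and the constants span a dense subspace of $C(\cP)$.  By the
Arzel\`a--Ascoli theorem and a diagonal argument, there is a subsequence along
which $P_N(t)$ converges weakly to some $P(t)$ for every $t\ge0$.  The curve
$P(t)$ is weakly continuous, and $P(0)$ is the Dirac mass at $\theta_0$.

For $\varphi\ge0$, \eqref{eq:moments} and Lemma~\ref{lem:pauli}(i) give
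\[
 \int\Bigl(\int\varphi\dd\mu\Bigr)^n\dd P(t)\le\Bigl(\int\varphi\dd x\Bigr)^n .
\]
Letting $n\to\infty$, we find that $\int\varphi\dd\mu\le\int\varphi\dd x$
almost surely.  Applying this to countably many $\varphi$ shows that $P(t)$ is
concentrated on $\cK$.

\subsection{The Liouville equation and superposition}

Fix $\varphi$ and $\epsilon>0$.  Let $J_1$ be the product of $A_\varphi$ and a
smooth cutoff to a small neighborhood of the diagonal.  By \eqref{eq:A}, we can
arrange that $\sup_y\int|J_1(x,y)|\dd x\le\epsilon$.  The kernel
$A_\varphi-J_1$ is continuous and vanishes at infinity in $\R^4$.  Thus
\[
 A_\varphi=J_1+J_2+\sum_{r=1}^Rf_r\otimes g_r,\qquad
 \|J_2\|_{L^\infty}\le\epsilon,\qquad f_r,g_r\in C_c^\infty(\R^2).
\]
Let $Q(\mu)=\frac12\sum_r\int f_r\dd\mu\int g_r\dd\mu$.  By
Lemma~\ref{lem:pauli}(ii),
\begin{equation}\label{eq:classical-approx}
 \sup_{\theta\in\cK}|\cN(\theta,\varphi)-Q(\theta)|\le\epsilon .
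\end{equation}
In particular, $\cN(\cdot,\varphi)$ is continuous on $\cK$.  The same lemma,
Proposition~\ref{prop:commutator} and \eqref{eq:moments} show that the
expectation of $i[H_N,X_\varphi]-\widehat Q$ is at most $\epsilon+o(1)$ in
modulus, uniformly over unit vectors.  The norm of an operator is at most
twice its numerical radius, so
\begin{equation}\label{eq:quantum-approx}
 \limsup_{N\to\infty}\bigl\|i[H_N,X_\varphi]-\widehat Q\bigr\|\le2\epsilon .
\end{equation}
We insert \eqref{eq:quantum-approx} in the time integral of
\eqref{eq:leibniz}, let $N\to\infty$ using \eqref{eq:moments}, and then let
$\epsilon\to0$ using \eqref{eq:classical-approx}.  This gives
\begin{equation}\label{eq:liouville}
 \int F\dd P(t)-\int F\dd P(0)
 =\int_0^t\!\!\int_\cK\sum_{j=1}^n\cN(\theta,\varphi_j)
 \prod_{i\ne j}\Bigl(\int\theta\varphi_i\Bigr)\dd P(s)\dd s .
\end{equation}

We use the superposition principle of Ambrosio and Trevisan
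\cite[Theorem~7.1]{AT} in the following form.  Let $b=(b_i)$ be a Borel vector
field on $\R^\infty$ with each $b_i$ bounded.  Let $(\nu_t)_{0\le t\le T}$ be a
weakly continuous curve of probability measures such that
\[
 \frac d{dt}\int f\dd\nu_t=\int\sum_ib_i\partial_if\dd\nu_t
\]
for all smooth $f$ that depend on finitely many coordinates and have bounded
derivatives.  Then there is a probability measure on $C([0,T];\R^\infty)$ that
has the marginals $\nu_t$ and is concentrated on integral curves of $b$.

Choose a sequence $(\varphi_i)$ that is dense in $C_c^\infty(\R^2)$ for the
$C^2$ norm.  The map $\theta\mapsto(\int\theta\varphi_i)_i$ identifies $\cK$
with a compact subset of $\R^\infty$.  Put $b_i=\cN(\theta,\varphi_i)$ on $\cK$
and $b_i=0$ elsewhere.  Equation \eqref{eq:liouville} is the required identity
for polynomials $f$.  It extends to smooth $f$ by approximation in $C^1$ on
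compact sets.

We obtain a measure on curves with the marginals $P(t)$.  Almost every curve
lies in $\cK$ at rational times, and hence at all times.  It starts at
$\theta_0$ and satisfies \eqref{eq:weak} for every $\varphi_i$.  Since
$|\cN(\theta,\varphi)|\le C\|\nabla^2\varphi\|_{L^\infty}$, it satisfies
\eqref{eq:weak} for every $\varphi$.  The set of weak solutions on a bounded
interval is compact, because $\cN(\cdot,\varphi)$ is bounded and continuous.
A diagonal limit as $T\to\infty$ therefore gives a measure $\mathbb P$ on global
weak solutions with the marginals $P(t)$.  This proves (i) and the first part
of (ii).

\subsection{Conservation laws and classical solutions}

The remaining assertions follow from known properties of bounded weak
solutions; compare \cite{IV,Serfaty}.  We include the short proofs.  Testing
\eqref{eq:weak} with a cutoff $\chi(x/R)$ and letting $R\to\infty$ gives
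conservation of mass.

Let $\theta$ and $\bar\theta$ be weak solutions, and set $w=\theta-\bar\theta$
and $\psi=\Lambda^{-1}w$.  Then $w$ is bounded in $L^2\cap\dot H^{-1/2}$, and
\[
 \partial_tw=-\operatorname{div}\bigl(\theta\nabla^\perp\psi+w\bar u\bigr),
\]
with a flux in $L^\infty_tL^2_x$.  We project onto the frequencies
$\epsilon<|\xi|<1/\epsilon$, pair with $\psi$, and let $\epsilon\to0$.  Since
$\nabla^\perp\psi\cdot\nabla\psi=0$, this yields
\begin{equation}\label{eq:relative}
 \mathcal H(w(t))=\mathcal H(w(0))+\int_0^t\!\!\int w\,\bar u\cdot\nabla\psi .
\end{equation}
The choice $\bar\theta=0$ gives conservation of the Hamiltonian.

Suppose now that $\nabla\bar u\in L^1(0,T;L^\infty)$.  Let $W$ be the harmonic
extension of $\psi$ to the upper half-space.  Green's formula and
$\operatorname{div}\bar u=0$ give
\[
 \Bigl|\int w\,\bar u\cdot\nabla\psi\Bigr|
 =\Bigl|\int_{\R^3_+}\sum_{i,j=1}^2
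 \partial_i\bar u^j\,\partial_iW\,\partial_jW\Bigr|
 \le2\|\nabla\bar u\|_{L^\infty}\mathcal H(w).
\]
This holds first when $w$ has Fourier support in an annulus.  It then holds by
density, since $\bar u$ is bounded at almost every time.  By
\eqref{eq:relative} and Gronwall's inequality, $\theta=\bar\theta$ on $[0,T]$
if the data agree.  Thus, for $t\le T$, every limit $P(t)$ is the Dirac mass at
$\bar\theta(t)$, and (iii) follows.

\section{Sharp fronts}\label{sec:front}

Let $D_t$ be a regular front.  In this section constants depend only on the
front.

\subsection{The signed distance as a test function}

Let $d(t,x)$ be the signed distance to $\partial D_t$, positive in $D_t$.
Choose $\rho\in(0,1)$ so small that
\[
 (s,r)\longmapsto z^r(s):=z(t,s)+rn(t,s)
\]
is a diffeomorphism of $\Sigma\times[-2\rho,2\rho]$ onto $\{|d|\le2\rho\}$,
with bi-Lipschitz bounds uniform in $t$.  Here different components of
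$\Sigma$ are at distance one from each other.  On this set
\begin{equation}\label{eq:distance}
 d(t,z^r(s))=r,\qquad\nabla d=n(t,s),\qquad
 \partial_td=-\partial_tz(t,s)\cdot n(t,s),
\end{equation}
and $\nabla^2d$ is a bounded multiple of $n^\perp\otimes n^\perp$.

Let $\zeta$ be smooth, odd and nondecreasing, with $\zeta(r)=r$ for
$|r|\le\rho$ and $\zeta(r)=\zeta(2\rho)$ for $r\ge2\rho$.  Define
\[
 \Phi=\zeta(d),\qquad\phi=\Phi+\zeta(2\rho),\qquad A=A_\phi .
\]
Then $\phi\ge0$ has compact support, $\|\phi(t)\|_*\le C$, and $|\Phi|$ is
comparable to $\min\{|d|,1\}$.

\begin{lemma}\label{lem:geometry}
For all $t\in[0,T]$ and $x\in\R^2$,
\begin{gather}
 \int_{|d(y)|\le|d(x)|}|A(x,y)|\dd y\le C|\Phi(x)|,\label{eq:strip}\\
 \Bigl|\partial_t\Phi(x)+\int_{D_t}A(x,y)\dd y\Bigr|\le C|\Phi(x)| .
 \label{eq:linear}
\end{gather}
Moreover, $\iint_{D_t\times D_t}A=0$ and
$\frac d{dt}\int_{D_t}\phi=\int_{D_t}\partial_t\Phi$.
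\end{lemma}

\begin{proof}
Suppose that $|d(x)|\ge\rho$.  It is enough to show that the left sides are
bounded.  In \eqref{eq:strip}, only points with $|d(y)|\le2\rho$ contribute,
because $\nabla\Phi$ vanishes where $|d|\ge2\rho$.  Both bounds then follow
from \eqref{eq:A}.

Now let $x=z^r(s)$ with $|r|\le\rho$, and put $h=x-y$ and $n=n(t,s)$.  Taylor's
formula at $x$ gives
\[
 h^\perp\cdot\bigl(\nabla\Phi(x)-\nabla\Phi(y)\bigr)
 =O\bigl(|h|\,|h\cdot n|+|h|^3\bigr),
 \qquad h\cdot n=\Phi(x)-\Phi(y)+O(|h|^2).
\]
The first relation uses the form of $\nabla^2d$.  For $y=z^{r'}(s')$ with
$|r'|\le|r|$, it follows that
\[
 |A(x,y)|\le C\Bigl(1+\frac{|r-r'|}{|s-s'|^2+|r-r'|^2}\Bigr).
\]
The integral of the right side in $s'$ is bounded uniformly in $r'$.
Integration over $|r'|\le|r|$ proves \eqref{eq:strip}.

By \eqref{eq:strip}, we may replace $D_t$ by $D^r=\{d>r\}$ in
\eqref{eq:linear}, at the cost of an error $O(|r|)$.  As a function of $y$, the
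kernel $A(x,y)$ is the curl of the bounded $W^{1,1}_{\rm loc}$ vector field
$G(x-y)(\nabla\Phi(y)-\nabla\Phi(x))$.  Since $\Phi$ is constant on
$\partial D^r$, Stokes' theorem gives
\[
 \int_{D^r}A(x,y)\dd y
 =-\int_\Sigma G\bigl(z^r(s)-z^r(s')\bigr)\,n(s)\cdot\partial_sz^r(s')\dd s' .
\]
The factor $G(z^r(s)-z^r(s'))$ and its derivative in $r$ are
$O(|s-s'|^{-1})$.  The factor $n(s)\cdot\partial_sz^r(s')$ and its derivative
in $r$ are $O(|s-s'|)$.  Hence the integral is Lipschitz in $r$.  At $r=0$ it
equals $\partial_tz\cdot n$, by \eqref{eq:contour}.  Together with
\eqref{eq:distance}, this proves \eqref{eq:linear}.

Let $\bar\psi=G*\one_{D_t}\in H^1_{\rm loc}$.  Then
\[
 \frac12\iint_{D_t\times D_t}A
 =\int_{D_t}\nabla^\perp\bar\psi\cdot\nabla\Phi
 =-\int_{D_t}\operatorname{div}(\bar\psi\,\nabla^\perp\Phi)=0,
\]
because $\nabla^\perp\Phi$ is tangent to $\partial D_t$.  The last identity of
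the lemma holds because $\Phi=0$ on $\partial D_t$ and $|D_t|$ is constant.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:front}}

Put $\bar\theta=\one_{D_t}$ and $w=\theta_N-\bar\theta$.  Since
$0\le\theta_N\le1$, we have $\Phi w\le0$.  Since also $\int w=0$,
\begin{equation}\label{eq:functional}
 \cM(t):=\int|\Phi||w|=\int_{D_t}\phi-\int\phi\,\theta_N .
\end{equation}
This quantity is comparable to $\cM_N(t)$.  For $0<\epsilon\le\rho$ we have
$\|w\|_{L^1}\le C\epsilon+\cM/\epsilon$.  Optimizing in $\epsilon$, and using
$\|w\|_{L^1}\le2$ when $\cM>\rho^2$, we get
\begin{equation}\label{eq:l1}
 \|w\|_{L^1}\le C\cM^{1/2}.
\end{equation}

We differentiate \eqref{eq:functional} and apply
Proposition~\ref{prop:commutator} with $D=D_t$.  Then we write
\[
 \theta_N^{(2)}=\bar\theta\otimes\bar\theta+w\otimes\bar\theta
 +\bar\theta\otimes w+w^{(2)},
\]
and use the symmetry of $A$ and the last two identities of
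Lemma~\ref{lem:geometry}.  This gives
\begin{equation}\label{eq:derivative}
\begin{split}
 \cM'={}&-\int w(x)\Bigl(\partial_t\Phi(x)+\int_{D_t}A(x,y)\dd y\Bigr)\dd x
 -\frac12\iint A\,w^{(2)}\\
 &+O\bigl(\ell\log N\,(\|w\|_{L^1}+\ell)\bigr).
\end{split}
\end{equation}
By \eqref{eq:linear}, the first term is $O(\cM)$.

For the second term we use Lemma~\ref{lem:pair}.  By symmetry and
\eqref{eq:strip},
\[
 \iint|A|\min\{|w(x)|,|w(y)|\}
 \le2\int|w(x)|\int_{|d(y)|\le|d(x)|}|A(x,y)|\dd y\dd x\le C\cM .
\]
Next, \eqref{eq:A} and the bound
$|D_t\,\triangle\,(D_t+h)|\le C|h|$ give
\[
 \iint|A|\,c(x-y)\,|w(x)|\le C\ell\|w\|_{L^1},\qquad
 \iint|A|\,c(x-y)\,|\bar\theta(x)-\bar\theta(y)|\le C\ell^2 .
\]
It remains to consider the exchange term
$\bar\theta(x)\bar\theta(y)c(x-y)^2$.  On each circle centered at $x$, the
integral of $A(x,\cdot)$ is a multiple of the circulation of the gradient field
$\nabla\Phi(x)-\nabla\Phi(\cdot)$, and so it vanishes.  Therefore
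$\int_{\R^2}A(x,y)c(x-y)^2\dd y=0$, and
\[
 \Bigl|\iint_{D_t\times D_t}A\,c^2\Bigr|
 =\Bigl|\iint_{D_t\times D_t^c}A\,c^2\Bigr|\le C\ell^2 .
\]

Inserting these bounds and \eqref{eq:l1} in \eqref{eq:derivative}, we obtain
\[
 \cM'\le C\cM+C\ell\log N\,\bigl(\cM^{1/2}+\ell\bigr)
 \le C\cM+C\ell^2\log^2N .
\]
Gronwall's inequality, \eqref{eq:scaling} and \eqref{eq:l1} prove
\eqref{eq:stability}.  Lemma~\ref{lem:slater}, applied to $\phi(0,\cdot)$ and
$D_0$, provides Slater determinants with $\cM(0)\le C\ell^2$.  Estimate
\eqref{eq:rate} then follows from \eqref{eq:chaos}.

For the lower bound, let $0<r\le\min\{\ell/8,\rho\}$.  By
Lemma~\ref{lem:pauli}(v),
\[
 |w(z^r(s))|+|w(z^{-r}(s))|
 =1-\theta_N(z^r(s))+\theta_N(z^{-r}(s))\ge\frac12 .
\]
Integration in $s$ and $r$ gives $\|w\|_{L^1}\ge C^{-1}\ell$.\qed

\subsection{Initial states for general data}

Call $\theta_0\in\cK$ attainable if $\mu_N(0)\to\theta_0$ in probability for
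some sequence of states.  By a diagonal argument, the attainable data form a
closed subset of $\cK$.

Let $D$ be a smooth bounded open set of area one.  The construction of $\phi$,
formula \eqref{eq:functional} and the bound \eqref{eq:l1} use only the geometry
of $D$.  Thus Lemma~\ref{lem:slater} gives states with $\theta_N\to\one_D$ in
$L^1$.  By \eqref{eq:chaos} with $m=2$, the variance of $\int\varphi\dd\mu_N$
tends to zero, so $\one_D$ is attainable.

Every $\theta_0\in\cK$ of mass one is a vague limit of such indicators.  To see
this, fill the proper fraction of each square of a fine grid, approximate the
resulting set in measure by a smooth bounded set, and dilate it to area one.
Hence $\theta_0$ is attainable, and the proof of Theorem~\ref{thm:global} is
complete.\qed

\appendix

\section{The unprojected Schr\"odinger equation}\label{app:full}

On the antisymmetric subspace of $L^2(\R^{2N})$ consider
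\[
 H^\omega=\omega K+V_N,\qquad
 K=\frac12\sum_{j=1}^N\bigl(\ell^2|\mathsf p_j|^2-1\bigr),\qquad
 V_N=\sum_{i<j}\frac1{|x_i-x_j|},
\]
where $\omega>0$ is the cyclotron frequency.  The spectrum of $K$ is
$\{0,1,2,\dots\}$, and its kernel is $\cF_N$.

\begin{proposition}
The operator $H^\omega$ is self-adjoint on the domain of $K$.  For every unit
vector $\Psi_0\in\cF_N$ and every $t\ge0$,
\[
 \bigl\|e^{-itH^\omega}\Psi_0-e^{-itH_N}\Psi_0\bigr\|
 \le C(1+t)\frac{N^5}{\omega}.
\]
\end{proposition}

\begin{proof}
An antisymmetric function $\Xi$ is odd in $h=x_1-x_2$ when $x_1+x_2$ and the
other variables are fixed.  The Poincar\'e inequality on circles gives
\[
 \int_{|h|<\ell}|h|^{-2}|\Xi|^2\le\int_{|h|<\ell}|\nabla_h\Xi|^2 .
\]
We have $\mathsf p_1-\mathsf p_2=-2i\nabla_h-h^\perp/(2\ell^2)$, and
$|h|^{-1}\le\ell^{-1}$ in the complementary region.  It follows that
$\||h|^{-1}\Xi\|\le C\ell^{-1}\|(K+1)^{1/2}\Xi\|$.  Summing over pairs,
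\[
 \|V_N\Xi\|\le B\|(K+1)^{1/2}\Xi\|,\qquad B=CN^{5/2}.
\]
The Kato--Rellich theorem gives self-adjointness.

Let $P$ be the projection onto $\cF_N$, let $\Psi(t)=e^{-itH_N}\Psi_0$, and
define the corrector $\chi=-\omega^{-1}K^{-1}(1-P)V_N\Psi$.  Then
\[
 (i\partial_t-H^\omega)(\Psi+\chi)=i\partial_t\chi-V_N\chi .
\]
Since $\|H_N\|\le B$, we have $\|\chi\|\le B/\omega$ and
$\|\partial_t\chi\|+\|V_N\chi\|\le3B^2/\omega$.  Duhamel's formula completes
the proof.
\end{proof}

If $\omega\ge N^6$, the laws of the positions for the two evolutions differ in
total variation by at most $C(1+t)/N$.  Consequently
Theorem~\ref{thm:global} and the estimates \eqref{eq:stability} and
\eqref{eq:rate} hold for $e^{-itH^\omega}\Psi_N(0)$ as well.

\begin{thebibliography}{99}

\bibitem{AT} L.~Ambrosio and D.~Trevisan,
\emph{Well-posedness of Lagrangian flows and continuity equations in metric
measure spaces}, Anal. PDE \textbf{7} (2014), 1179--1234.

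\bibitem{BP} I.~Ben-Porat,
\emph{Derivation of Euler's equations of perfect fluids from von Neumann's
equation with magnetic field}, J. Stat. Phys. \textbf{190} (2023).

\bibitem{CCGS} A.~Castro, D.~C\'ordoba and J.~G\'omez-Serrano,
\emph{Existence and regularity of rotating global solutions for the generalized
surface quasi-geostrophic equations}, Duke Math. J. \textbf{165} (2016),
935--984.

\bibitem{ChenSun} S.~Chen and Y.~Sun,
\emph{On SQG patches with $H^2$ regularity}, arXiv:2611.31923.

\bibitem{CIN} P.~Constantin, M.~Ignatova and Q.-H.~Nguyen,
\emph{Weak solutions for inviscid SQG with Lorentz data}, arXiv:2607.24500.

\bibitem{CMT} P.~Constantin, A.~J.~Majda and E.~Tabak,
\emph{Formation of strong fronts in the 2-D quasigeostrophic thermal active
scalar}, Nonlinearity \textbf{7} (1994), 1495--1533.

\bibitem{CCG} A.~C\'ordoba, D.~C\'ordoba and F.~Gancedo,
\emph{Uniqueness for SQG patch solutions}, Trans. Amer. Math. Soc. Ser. B
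\textbf{5} (2018), 1--31.

\bibitem{Dai} M.~Dai,
\emph{Hamiltonian loss for inviscid SQG in $L^p$ with $p<3$},
arXiv:2612.34843.

\bibitem{DLP} L.~De Rosa, M.~Latocca and J.~Park,
\emph{Global existence, Hamiltonian conservation and vanishing viscosity for
the surface quasi-geostrophic equation}, preprint (2025).

\bibitem{DY} L.~De Rosa and U.~K.~Yuzbasioglu,
\emph{Hamiltonian compactness and dissipation for the generalized SQG equation
in the inviscid limit}, arXiv:2604.19732.

\bibitem{FH} J.~Fischer and S.~Hensel,
\emph{Weak--strong uniqueness for the Navier--Stokes equation for two fluids
with surface tension}, Arch. Ration. Mech. Anal. \textbf{236} (2020),
967--1087.

\bibitem{Gancedo} F.~Gancedo,
\emph{Existence for the $\alpha$-patch model and the QG sharp front in Sobolev
spaces}, Adv. Math. \textbf{217} (2008), 2569--2598.

\bibitem{GMP} S.~M.~Girvin, A.~H.~MacDonald and P.~M.~Platzman,
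\emph{Magneto-roton theory of collective excitations in the fractional quantum
Hall effect}, Phys. Rev. B \textbf{33} (1986), 2481--2494.

\bibitem{IV} P.~Isett and V.~Vicol,
\emph{H\"older continuous solutions of active scalar equations}, Ann. PDE
\textbf{1} (2015), Art.~2.

\bibitem{JS} R.~L.~Jerrard and D.~Smets,
\emph{On the motion of a curve by its binormal curvature}, J. Eur. Math. Soc.
\textbf{17} (2015), 1487--1515.

\bibitem{LSY} E.~H.~Lieb, J.~P.~Solovej and J.~Yngvason,
\emph{Ground states of large quantum dots in magnetic fields}, Phys. Rev. B
\textbf{51} (1995), 10646--10665.

\bibitem{Marchand} F.~Marchand,
\emph{Existence and regularity of weak solutions to the quasi-geostrophic
equations in the spaces $L^p$ or $\dot H^{-1/2}$}, Comm. Math. Phys.
\textbf{277} (2008), 45--67.

\bibitem{PR} D.~P\'erice and N.~Rougerie,
\emph{Gyrokinetic limit of the 2D Hartree equation in a large magnetic field},
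preprint (2024).

\bibitem{PP} S.~Petrat and P.~Pickl,
\emph{A new method and a new scaling for deriving fermionic mean-field
dynamics}, Math. Phys. Anal. Geom. \textbf{19} (2016), Art.~3.

\bibitem{Resnick} S.~Resnick,
\emph{Dynamical problems in non-linear advective partial differential
equations}, Ph.D. thesis, University of Chicago, 1995.

\bibitem{Rodrigo} J.~L.~Rodrigo,
\emph{On the evolution of sharp fronts for the quasi-geostrophic equation},
Comm. Pure Appl. Math. \textbf{58} (2005), 821--866.

\bibitem{Schochet} S.~Schochet,
\emph{The point-vortex method for periodic weak solutions of the 2-D Euler
equations}, Comm. Pure Appl. Math. \textbf{49} (1996), 911--965.

\bibitem{Serfaty} S.~Serfaty,
\emph{Mean field limit for Coulomb-type flows}, with an appendix by
M.~Duerinckx and S.~Serfaty, Duke Math. J. \textbf{169} (2020), 2887--2935.

\bibitem{SV} T.~C.~Sideris and L.~Vega,
\emph{Stability in $L^1$ of circular vortex patches}, Proc. Amer. Math. Soc.
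\textbf{137} (2009), 4199--4202.

\bibitem{Spohn} H.~Spohn,
\emph{On the Vlasov hierarchy}, Math. Methods Appl. Sci. \textbf{3} (1981),
445--455.

\bibitem{WD} C.~Wexler and A.~T.~Dorsey,
\emph{Contour dynamics, waves, and solitons in the quantum Hall effect},
Phys. Rev. B \textbf{60} (1999), 10971--10983.

\end{thebibliography}

\end{document}
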